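\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Note}{Note}
\numberwithin{equation}{section}

\newcommand{\LL}{{\mathbb L}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\JJ}{{\mathbb J}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Oriented geodesics of a negatively curved 3-manifold]{On the space of oriented geodesics of a negatively curved 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler structure, hyperbolic 3-space, cross-ratio, M\"obius rigidity}
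\subjclass{Primary: 53C24; Secondary: 53C22, 51M10}

\begin{abstract}
Let $M$ be a complete simply connected Riemannian 3-manifold with curvature bounded above by a negative constant, and let $\LL(M)$ be its space of oriented geodesics. We prove that the symplectic form of $\LL(M)$ is K\"ahler, for a complex structure in which the two endpoints of a geodesic vary holomorphically, if and only if $M$ has constant curvature. The structure is then, up to sign and scale, the one found by Georgiou and Guilfoyle. The main step is a rigidity theorem: every cross-ratio preserving homeomorphism from the boundary at infinity of $M$ to that of $\HH^3$ extends to an isometry. This needs no group action, no lower curvature bound and no comparison of the curvature with $-1$. As an application, we obtain marked length spectrum rigidity for hyperbolic 3-manifolds of possibly infinite volume whose limit set is the whole sphere.
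\end{abstract}

\maketitle

The oriented geodesics of a Hadamard 3-manifold $M$ form a 4-manifold $\LL(M)$ with a canonical symplectic form $\Omega$. When $M$ is hyperbolic space $\HH^3$, rotating Jacobi fields through a right angle defines a complex structure $\JJ_0$ (cf. Hitchin \cite{hitch}). Georgiou and Guilfoyle \cite{gg} proved that the two endpoints of a geodesic give holomorphic coordinates for $\JJ_0$, identifying $\LL(\HH^3)$ with $\PP^1\times\PP^1$ minus the reflected diagonal $\overline\Delta$. They also proved that $\JJ_0$ and $\Omega$ define a neutral K\"ahler metric which is conformally flat and scalar flat, and whose connected isometry group is that of $\HH^3$.

Since then, the invariant structures on the geodesic spaces of other space forms and of rank one symmetric spaces have been determined and studied \cite{salvai} \cite{agk} \cite{anc}. In these works $M$ is homogeneous, and uniqueness is proved among invariant structures. Our aim is to remove both assumptions.

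Throughout, $(M,g)$ is a smooth, complete, simply connected Riemannian 3-manifold with sectional curvature at most $-k^2$, for some $k>0$. Its boundary at infinity $\partial M$ is a topological 2-sphere. We call a complex structure on $\LL(M)$ \emph{asymptotic} if the past and future endpoint maps are holomorphic, each for some complex structure on $\partial M$ (see Definition \ref{d:asym}). Such structures also exist in variable curvature. It is the K\"ahler condition which is rigid:

\medskip
\noindent{\bf Theorem 1}: {\it
The form $\Omega$ is K\"ahler for some asymptotic complex structure $\JJ$ on $\LL(M)$ if and only if $M$ has constant curvature. In that case $\JJ=\pm\JJ_0$.}
\medskip

The existence in constant curvature is the result of \cite{gg}. The converse, and uniqueness without any invariance, are what we add. In particular, every K\"ahler metric obtained in this way is conformally flat and scalar flat.

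The K\"ahler condition turns out to force the cross-ratio on $\partial M$ to be a multiple of that of the round sphere. Most of our work goes into recovering $M$ from this information. A homeomorphism of boundaries is called \emph{M\"obius} if it preserves the cross-ratio (see Definition \ref{d:cross}).

\medskip
\noindent{\bf Theorem 2}: {\it
Every M\"obius homeomorphism $\partial M\to\partial\HH^3$ extends to an isometry $M\to\HH^3$.}
\medskip

The isometry theorem of \cite{gg} recovers the symmetries of $\HH^3$ from $\LL(\HH^3)$. We can now recover the space itself:

\medskip
\noindent{\bf Theorem 3}: {\it
Let $\Psi:\LL(M)\to\LL(\HH^3)$ be a symplectic diffeomorphism such that two geodesics have the same future (respectively past) endpoint if and only if their images do. Then $\Psi$ is induced by an isometry $M\to\HH^3$.}
\medskip

Our last result concerns closed geodesics. It allows infinite volume, and applies for example to the infinite cyclic cover of a closed fibred hyperbolic 3-manifold, with a metric $g$ that need not be periodic.

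\medskip
\noindent{\bf Theorem 4}: {\it
Let $N$ be a complete hyperbolic 3-manifold whose limit set is the whole sphere. Let $g$ be a smooth metric on $N$, bi-Lipschitz to the hyperbolic metric, with curvature bounded above by a negative constant. If every closed hyperbolic geodesic is freely homotopic to a closed $g$-geodesic of the same length, then $g$ is isometric to the hyperbolic metric.}
\medskip

Section 1 describes $\LL(M)$ in terms of Busemann functions. In section 2 we assume that the cross-ratio is round, and compare two measures on the sphere at infinity. From this comparison we build, in section 3, a vector field on $M$ whose divergence has a sign, and deduce Theorem 2. Theorem 1 is proved in section 4, and Theorems 3 and 4 in section 5.

Whether M\"obius maps between boundaries of negatively curved spaces extend to isometries is a well-known question; see \cite{bis15} \cite{biscpt}. The conclusion of Theorem 2 is due to Bourdon \cite{bou96} when the curvature of $M$ is at most $-1$. That bound is tied to the normalisation of the cross-ratio, and is not available in the setting of Theorem 1. For maps equivariant under a cocompact group, it follows from the work of Hamenst\"adt \cite{ham} and Besson, Courtois and Gallot \cite{bcg}; related results in finite volume are in \cite{ps}. Biswas has shown that M\"obius maps extend to rough isometries \cite{bis15}, and treats compactly supported deformations and surfaces of pinched curvature in \cite{biscpt} \cite{bissurf}. The parallel problem for asymptotically hyperbolic metrics has been studied for deformations and analytic metrics \cite{ggsu}, for surfaces \cite{lef}, and within a conformal class \cite{hm}. To our knowledge, Theorem 2 was not known without one of these additional hypotheses. Our proof is specific to dimension three and to the model $\HH^3$, and does not settle the general question.

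Several ingredients have earlier sources. The interpretation of the cross-ratio as a symplectic area goes back to Otal \cite{otal}, and the structure preserved in Theorem 3 is that studied by Kanai \cite{kanai}. The principle that the cross-ratio determines the Liouville measure is due, in the cocompact case, to Hamenst\"adt \cite{ham}, whose paper also draws on the Blaschke--Santal\'o inequality. Proposition \ref{p:diff} uses Minty's parametrisation of a monotone graph \cite{minty}. The main new step is the divergence inequality of section 3, which takes the place of integration over a compact quotient.

\section{The space of oriented geodesics of $M$}

Let $SM$ be the unit tangent bundle, $\varphi_t$ the geodesic flow and $X$ its generator. A prime on a field along a geodesic denotes the covariant derivative, and the Jacobi equation is written $Y''+RY=0$. We write a tangent vector to $SM$ as the pair $(Y,Y')$ of its horizontal and vertical parts.

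\begin{Def}
Let $\LL(M)$ be the quotient of $SM$ by the geodesic flow. Its tangent space at $\gamma$ consists of the Jacobi fields orthogonal to $\gamma$, and its symplectic form is
\[
\Omega(Y,Z)=g(Y,Z')-g(Z,Y').
\]
\end{Def}

The pull-back of $\Omega$ to $SM$ is $-d\alpha$, where $\alpha_v(Y,Y')=g(v,Y)$ is the contact form.

We recall some standard facts \cite{bgs} \cite{hih} \cite{bou95}. Let $E:SM\to\partial M$ send a vector to the future endpoint of its geodesic. The restriction of $E$ to each sphere $S_xM$ is a homeomorphism, whose inverse we call $\theta_x$. The future and past endpoints define maps $E_\pm:\LL(M)\to\partial M$, and $(E_+,E_-)$ is a homeomorphism onto the complement of the diagonal in $\partial M\times\partial M$.

Fix $o\in M$, and let $b_\xi$ be the Busemann function of $\xi\in\partial M$ that vanishes at $o$. It is convex and $C^2$, with $\nabla b_\xi(x)=-\theta_x(\xi)$. For $v\in S_xM$, let $U(v)$ be the Hessian of $b_{E(v)}$ at $x$. It annihilates $v$, and on $v^\perp$ it satisfies $U(v)\geq k$. Along a geodesic,
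\begin{equation}\label{e:ric}
U'=U^2+R.
\end{equation}
The Hessian at $x$ of the distance from $\exp_x(Tv)$ differs from $U(v)$ by at most $1/T$, so $U$ is continuous on $SM$. Thus $b_\xi(x)$ and its first two derivatives in $x$ are jointly continuous in $(x,\xi)$. We set
\[
S(v)={\textstyle\frac12}\big(U(v)+U(-v)\big):v^\perp\to v^\perp .
\]

\begin{Def}\label{d:cross}
For distinct $\xi,\eta\in\partial M$, let
\[
\ell(\xi,\eta)=\min_M(b_\xi+b_\eta),\qquad \Phi_x(\xi,\eta)=b_\xi(x)+b_\eta(x)-\ell(\xi,\eta).
\]
The \emph{cross-ratio} is
\[
[\xi_0,\xi_1;\eta_0,\eta_1]=\ell(\xi_0,\eta_0)+\ell(\xi_1,\eta_1)-\ell(\xi_0,\eta_1)-\ell(\xi_1,\eta_0).
\]
A homeomorphism between boundaries is \emph{M\"obius} if it preserves the cross-ratio of every four distinct points.
\end{Def}

The function $\Phi_x\geq0$ is twice the Gromov product based at $x$. It vanishes exactly when $x$ lies on the geodesic joining $\xi$ and $\eta$. The function $\ell=-\Phi_o$ is symmetric and continuous, and tends to $-\infty$ as $\xi\to\eta$. The cross-ratio does not depend on $o$. For the ball model of $\HH^3$, with boundary the unit sphere $S^2$ and $o$ the centre, $\ell$ is
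\[
\ell_0(\xi,\eta)=\log\frac{|\xi-\eta|^2}{4}.
\]

\begin{Prop}\label{p:rect}
The form $\Omega$ vanishes on any smooth surface in $\LL(M)$ on which $E_+$ or $E_-$ is constant. If $P:[0,1]^2\to\LL(M)$ is smooth, with $E_+(P(i,t))=\xi_i$ and $E_-(P(s,j))=\eta_j$ for $i,j\in\{0,1\}$ and all $s,t$, then
\[
\int_{[0,1]^2}P^*\Omega=[\xi_0,\xi_1;\eta_0,\eta_1].
\]
\end{Prop}
\begin{proof}
Lift the surface to a smooth family of unit vectors $v$ with foot points $y$. Where $E_+=\xi$ we have $v=-\nabla b_\xi(y)$, so that $\alpha=-d(b_\xi\circ y)$. Where $E_-=\eta$ we have $\alpha=d(b_\eta\circ y)$. This gives the first claim. For the second, Stokes' theorem expresses the integral as $-\oint\alpha$. This is the alternating sum of the values of $b_{\xi_i}+b_{\eta_j}$ at the four corners, and these values are $\ell(\xi_i,\eta_j)$.
\end{proof}

The next Proposition describes $\Phi_x$ near its zero set.

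\begin{Prop}\label{p:phi}
Fix $x\in M$.
\begin{enumerate}
\item[(i)] There is $c_x>0$ such that $\Phi_x(\xi,\eta)\geq c_x|\theta_x(\xi)+\theta_x(\eta)|^2$ for all $\xi\neq\eta$.
\item[(ii)] Let $u,\tilde u,v\in S_xM$, and let $p,\tilde p$ be the projections of $u,\tilde u$ to $v^\perp$. As $(u,\tilde u)\to(v,-v)$,
\[
\Phi_x(E(u),E(\tilde u))={\textstyle\frac14}\,g\big(S(v)^{-1}(p+\tilde p),p+\tilde p\big)+o(|p+\tilde p|^2).
\]
\end{enumerate}
\end{Prop}
\begin{proof}
Put $h=b_\xi+b_\eta$ and $Z=\theta_x(\xi)+\theta_x(\eta)=-\nabla h(x)$. Choose $\Lambda\geq2$ bounding the Hessian of $h$ on the unit ball about $x$, for all $\xi,\eta$. Then $h(\exp_x(Z/\Lambda))\leq h(x)-|Z|^2/(2\Lambda)$, which proves (i).

For (ii), take $\xi=E(u)$ and $\eta=E(\tilde u)$, and let $H(Y)=h(\exp_xY)$ for $Y\in v^\perp$. The gradient of $H$ at $0$ is $-(p+\tilde p)$, and its Hessian at $Y$ tends to $2S(v)>0$ as $(Y,u,\tilde u)\to(0,v,-v)$. Hence $H$ has a critical point $Y_0=\frac12S(v)^{-1}(p+\tilde p)+o(|p+\tilde p|)$, and $H(0)-H(Y_0)$ has the stated expansion.

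At $y=\exp_xY_0$, the vector $\nabla h=-\theta_y(\xi)-\theta_y(\eta)$ is orthogonal to the surface $\exp_x(v^\perp)$. It is also orthogonal to $\theta_y(\xi)-\theta_y(\eta)$, which is close to $2v$ and so transverse to this surface. Therefore $\nabla h(y)=0$, and $H(Y_0)=\ell(\xi,\eta)$.
\end{proof}

The map $E$ need not be differentiable. However, differentiability at one vector propagates along its geodesic.

\begin{Prop}\label{p:prop}
Identify $\partial M$ with $S^2$ by any homeomorphism. Suppose that $E|_{S_xM}$ is differentiable at $v$, with derivative $A(v):v^\perp\to T_{E(v)}S^2$. Then $E:SM\to S^2$ is differentiable at $v$, with
\begin{equation}\label{e:dE}
dE_v(Y,Y')=A(v)\big(Y'+U(v)Y\big).
\end{equation}
It is also differentiable at every $\varphi_tv$, and
\begin{equation}\label{e:detA}
|\det A(\varphi_tv)|=|\det A(v)|\exp\left(-\int_0^t\tr U(\varphi_\tau v)\,d\tau\right).
\end{equation}
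\end{Prop}
\begin{proof}
Let $u\in S_yM$ be close to $v$, with $y=\exp_xY$, and put $\xi=E(u)$. Since $u=-\nabla b_\xi(y)$ and the Hessian is jointly continuous, the parallel translate of $u$ to $x$ equals $\theta_x(\xi)-U(v)Y+o(|Y|)$ as $u\to v$. So $\theta_x\circ E:SM\to S_xM$ is differentiable at $v$, with derivative $Y'+U(v)Y$. Composing with $E|_{S_xM}$ gives (\ref{e:dE}).

As $E\circ\varphi_t=E$, the map $E$ is differentiable along the whole orbit. For an orthogonal Jacobi field $Y$ put $Z=Y'+UY$. Then $A(\varphi_tv)Z(t)$ does not depend on $t$, while (\ref{e:ric}) gives $Z'=UZ$. Taking determinants, we get (\ref{e:detA}).
\end{proof}

\section{Manifolds with a Round Boundary}

In this section and the next, $\partial M$ is identified with $S^2$ by a M\"obius homeomorphism. No differentiability of this identification is assumed.

We first renormalise the Busemann functions. The symmetric function $\delta=\ell-\ell_0$ has vanishing cross-ratio. Hence
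\[
\beta(\xi)={\textstyle\frac12}\big(\delta(\xi,\eta_0)+\delta(\xi,\eta_1)-\delta(\eta_0,\eta_1)\big)
\]
is independent of the distinct points $\eta_0,\eta_1\neq\xi$. It is continuous, and $\delta(\xi,\eta)=\beta(\xi)+\beta(\eta)$. We replace $b_\xi$ by $b_\xi-\beta(\xi)$. This leaves $\Phi_x$ unchanged, and now
\begin{equation}\label{e:norm}
\Phi_x(\xi,\eta)=b_\xi(x)+b_\eta(x)-\ell_0(\xi,\eta).
\end{equation}

\begin{Def}
Let $\sigma$ be the round probability measure on $S^2$. For $x\in M$, define a measure $\mu_x$ on $S^2$ and its mass $m(x)$ by
\[
d\mu_x(\xi)=e^{-2b_\xi(x)}d\sigma(\xi),\qquad m(x)=\mu_x(S^2).
\]
For a function $G$ on $S_xM$, let $\av{G}$ be its mean with respect to the round probability measure of $S_xM$.
\end{Def}

In $\HH^3$ the density of $\mu_x$ is the Poisson kernel, and $m=1$. In general we have an inequality. It comes from the Blaschke--Santal\'o inequality \cite{mp}: if $K\subset{\mathbb R}^n$ is a convex body with $K=-K$ and polar body $K^\circ$, then $\vol(K)\vol(K^\circ)\leq\vol(B^n)^2$, where $B^n$ is the Euclidean unit ball.

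\begin{Prop}\label{p:mass}
For every $x\in M$ we have $m(x)\leq1$.
\end{Prop}
\begin{proof}
Write $[a]\in\PP^1=S^2$ for the line spanned by $a\in\CC^2-\{0\}$. The chordal distance between $[a]$ and $[\tilde a]$ is $2|\det(a,\tilde a)|/(|a||\tilde a|)$. Define
\[
\|a\|=|a|\,e^{b_{[a]}(x)/2}.
\]
By (\ref{e:norm}), the inequality $\Phi_x\geq0$ reads $|\det(a,\tilde a)|\leq\|a\|\|\tilde a\|$. For each $a$, equality holds when $[\tilde a]$ is the other endpoint of the geodesic from $[a]$ through $x$. Thus $\|a\|=\max_{\tilde a}|\det(a,\tilde a)|/\|\tilde a\|$ is a norm on $\CC^2={\mathbb R}^4$. Let $K$ be its unit ball.

Now $\re\det(a,\tilde a)$ is the Euclidean inner product of $a$ with $j\tilde a$, where $j(a_1,a_2)=(\bar a_2,-\bar a_1)$ is an orthogonal map. So $jK\subset K^\circ$, and the Blaschke--Santal\'o inequality gives $\vol(K)\leq\vol(B^4)$. In polar coordinates, $\vol(K)/\vol(B^4)$ is the mean of $\|a\|^{-4}$ over $S^3$. The Hopf map takes the uniform measure to $\sigma$, so this mean is $m(x)$.
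\end{proof}

To compare $\mu_x$ with the round measure of $S_xM$ we need some regularity.

\begin{Prop}\label{p:diff}
For every $x\in M$, the map $E|_{S_xM}$ is differentiable almost everywhere.
\end{Prop}
\begin{proof}
Fix $v_0\in S_xM$, and choose a projective coordinate on $S^2$ in which $E(v_0)=0$ and $E(-v_0)=\infty$. For $u$ near $v_0$, let $z(u)$ be the coordinate of $E(u)$, and let $\zeta(u)$ be the reciprocal of the coordinate of $E(-u)$. These are continuous and vanish at $v_0$. In such coordinates, $\ell_0$ equals $\log|1-z\zeta|^2$ plus a function of $z$ and a function of $\zeta$.

Take $u_1,u_2$ near $v_0$. Put $\xi_i=E(u_i)$ and $\eta_i=E(-u_i)$, and write $\delta u=u_1-u_2$, and likewise for other quantities. As $\Phi_x(\xi_i,\eta_i)=0$, equation (\ref{e:norm}) gives
\[
\Phi_x(\xi_1,\eta_2)+\Phi_x(\xi_2,\eta_1)=[\xi_1,\xi_2;\eta_1,\eta_2]
=\log\left|1-\frac{\delta z\,\delta\zeta}{(1-z_1\zeta_2)(1-z_2\zeta_1)}\right|^2 .
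\]
By Proposition \ref{p:phi}(i), on a small enough disc about $v_0$,
\[
2c_x|\delta u|^2\leq-2\re(\delta z\,\delta\zeta)+|\delta z||\delta\zeta| .
\]
The function $\tau=z-\bar\zeta$ therefore satisfies
\[
|\delta\tau|^2=|\delta z|^2+|\delta\zeta|^2-2\re(\delta z\,\delta\zeta)\geq{\textstyle\frac12}|\delta z|^2+2c_x|\delta u|^2 .
\]
So $\tau$ is continuous and injective, hence a homeomorphism of the disc onto an open subset of $\CC$. Moreover, $u$ and $z$ are Lipschitz functions of $\tau$.

Consider the values of $\tau$ at which $u$ or $z$ is not differentiable, or at which the derivative of $u$ is singular. By Rademacher's theorem and the area formula, their image under $u$ is a null set. Off this null set, $\tau$ is a differentiable function of $u$, and so is $z$. Finitely many such discs cover $S_xM$.
\end{proof}

\begin{Def}
A vector $v\in S_xM$ is \emph{regular} if $E|_{S_xM}$ is differentiable at both $v$ and $-v$. For regular $v$, define
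\[
f(v)=e^{-2b_{E(v)}(x)}\,|\det A(v)|.
\]
\end{Def}

The regular vectors form a Borel set, on which $f$ is a Borel function. By Propositions \ref{p:prop} and \ref{p:diff}, this set is invariant under the geodesic flow and has full measure in every $S_xM$.

We shall use the fact that the change of variables formula holds for a continuous injective map on any Borel set where the map is differentiable \cite[3.1.8 and 3.2.5]{fed}. For $E|_{S_xM}$ it gives
\begin{equation}\label{e:change}
\av{Gf}\leq\int_{S^2}G(\theta_x(\xi))\,d\mu_x(\xi)\qquad\mbox{for all continuous }G\geq0 .
\end{equation}

\begin{Prop}\label{p:density}
At every regular vector,
\[
f(v)f(-v)\det S(v)=1,\qquad\qquad X\log f=2-\tr U .
\]
\end{Prop}
\begin{proof}
Put $\xi_0=E(v)$ and $\eta_0=E(-v)$. In the notation of Proposition \ref{p:phi}(ii), put $\xi=E(u)$ and $\eta=E(\tilde u)$. That Proposition gives
\[
\Phi_x(\xi,\eta)-\Phi_x(\xi,\eta_0)-\Phi_x(\xi_0,\eta)+\Phi_x(\xi_0,\eta_0)
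={\textstyle\frac12}g(S(v)^{-1}p,\tilde p)+o(|p|^2+|\tilde p|^2).
\]
If we substitute (\ref{e:norm}) on the left, the Busemann functions cancel and only the smooth function $\ell_0$ remains. Hence
\[
-\partial_\xi\partial_\eta\ell_0\big(A(v)p,A(-v)\tilde p\big)={\textstyle\frac12}g(S(v)^{-1}p,\tilde p).
\]
Direct differentiation shows that, at $(\xi_0,\eta_0)$, the form $-\partial_\xi\partial_\eta\ell_0$ is $2|\xi_0-\eta_0|^{-2}$ times the pairing given by the Euclidean reflection that exchanges $\xi_0$ and $\eta_0$. Taking determinants in orthonormal frames, we find
\begin{equation}\label{e:jac}
|\det A(v)|\,|\det A(-v)|\det S(v)=\frac{|\xi_0-\eta_0|^4}{16}.
\end{equation}
Since $\Phi_x(\xi_0,\eta_0)=0$, the right-hand side is $e^{2b_{\xi_0}(x)+2b_{\eta_0}(x)}$. This is the first identity, and it shows that $f>0$. The second follows from (\ref{e:detA}), because $b_{E(v)}$ decreases at unit rate along the geodesic.
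\end{proof}

The same computation controls the growth of $M$.

\begin{Prop}\label{p:growth}
There is a constant $C_0$ such that the sphere of radius $\rho$ about $o$ has area at most $C_0e^{2\rho}$, for all $\rho>0$.
\end{Prop}
\begin{proof}
The symplectic volume of $\LL(M)$ is Lebesgue measure in the initial data $(Y,Y')$ of orthogonal Jacobi fields. Let $\LL_\rho$ be the set of oriented geodesics that meet the open ball of radius $\rho$ about $o$. Parametrising them by their inward unit vectors on its boundary gives Crofton's formula: the volume of $\LL_\rho$ is $\pi$ times the area of the sphere.

Almost every geodesic is tangent to a regular vector $v$. By (\ref{e:dE}), the map $(E_+,E_-)$ is differentiable at such a geodesic, with derivative
\[
(Y,Y')\mapsto\big(A(v)(Y'+U(v)Y),\;A(-v)(-Y'+U(-v)Y)\big).
\]
By (\ref{e:jac}) its Jacobian is $|\xi-\eta|^4/4$, where $\xi$ and $\eta$ are the endpoints. So the volume of $\LL_\rho$ is at most the integral of $4|\xi-\eta|^{-4}$ over its image in $S^2\times S^2$.

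If a geodesic passes through a point $y$ of the ball, then $\ell_0(\xi,\eta)=b_\xi(y)+b_\eta(y)\geq-2\rho-2\max|\beta|$. Thus $|\xi-\eta|$ is at least a constant times $e^{-\rho}$ on the image, and the integral is at most a constant times $e^{2\rho}$.
\end{proof}

\section{The Rigidity of the Cross-Ratio}

We can now show that a round boundary forces constant curvature.

\setcounter{Thm}{1}
\begin{Thm}\label{t:mob}
Every M\"obius homeomorphism $\partial M\to\partial\HH^3$ extends to an isometry $M\to\HH^3$.
\end{Thm}

The proof takes two propositions. We construct a vector field $V$ and a function $D$ on $M$, with $\dv V\leq-e^{-2r}D$, where $r$ is the distance from $o$. We then show that $D$ is non-negative and controls the length of $V$. The weight $e^{-2r}$ exactly offsets the growth allowed by Proposition \ref{p:growth}, so that a standard cut-off argument gives $D=0$.

For regular $v$, set
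\[
w(v)={\textstyle\frac14}\log\frac{f(v)}{f(-v)},\qquad\qquad s(v)=\sqrt{\det S(v)} .
\]
Then $w$ is odd and $s$ is even in $v$. Propositions \ref{p:mass} and \ref{p:density}, together with (\ref{e:change}), give
\begin{equation}\label{e:w}
f=\frac{e^{2w}}{s},\qquad Xw=1-{\textstyle\frac12}\tr S,\qquad \av{\frac{\cosh2w}{s}}=\av{f}\leq1 .
\end{equation}
As $s$ is continuous and positive, $\av{|w|}$ is locally bounded on $M$.

\begin{Def}
For $x\neq o$ and $v\in S_xM$, let $c(v)=g(\nabla r,v)\in[-1,1]$. With $\psi=1-m\in[0,1]$, define
\[
V=e^{-2r}\big(\av{wv}-{\textstyle\frac12}\psi\nabla r\big),\qquad
D=k\psi+\av{{\textstyle\frac12}\tr S+(1-c)f+2cw-2}.
\]
\end{Def}

Both $V$ and $D$ are measurable and locally bounded on $M$.

\begin{Prop}\label{p:div}
The distributional divergence of $V$ is locally integrable, and
\[
\dv V\leq-e^{-2r}D .
\]
\end{Prop}
\begin{proof}
Let $\lambda$ be a test function on $M$. The function $\lambda w$ is $C^1$ along almost every orbit of the geodesic flow, and both it and $X(\lambda w)=g(\nabla\lambda,v)w+\lambda Xw$ are integrable on $SM$. The flow preserves the volume of $SM$, so $X(\lambda w)$ has integral zero. This says that $\dv\av{wv}=\av{Xw}$. By (\ref{e:w}),
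\begin{equation}\label{e:div1}
\dv\big(e^{-2r}\av{wv}\big)=e^{-2r}\av{1-{\textstyle\frac12}\tr S-2cw}.
\end{equation}

Differentiating under the integral sign shows that $\psi$ is $C^1$, with
\[
\nabla\psi(x)=-2\int_{S^2}\theta_x(\xi)\,d\mu_x(\xi).
\]
The field $\nabla r$ is bounded and $\Delta r$ is locally integrable, so the point $o$ contributes nothing to the following divergence:
\begin{align*}
\dv\big(-{\textstyle\frac12}e^{-2r}\psi\nabla r\big)
&=e^{-2r}\left(\psi+\int_{S^2}c\circ\theta_x\,d\mu_x-{\textstyle\frac12}\psi\Delta r\right)\\
&=e^{-2r}\left(1-\int_{S^2}(1-c\circ\theta_x)\,d\mu_x-{\textstyle\frac12}\psi\Delta r\right)\\
&\leq e^{-2r}\big(1-\av{(1-c)f}-k\psi\big).
\end{align*}
In the last line we used (\ref{e:change}) with $G=1-c\geq0$, the comparison $\Delta r\geq2k$, and $\psi\geq0$. Adding (\ref{e:div1}) completes the proof.
\end{proof}

\begin{Prop}\label{p:pos}
We have $D\geq0$, and $|V|\leq C_1e^{-2r}\sqrt D$ for a constant $C_1$ depending only on $k$. If $D(x)=0$, then $S(v)$ is the identity for every $v\in S_xM$.
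\end{Prop}
\begin{proof}
Averaging over $v\mapsto-v$, we get $\av{(1-c)f}=\av{h/s}$, where
\[
h=\cosh2w-c\sinh2w>0 .
\]
Therefore
\begin{equation}\label{e:squares}
D=k\psi+\av{{\textstyle\frac12}\tr S-s}+\av{\left(\sqrt s-\sqrt{h/s}\right)^2}+2\av{\sqrt h+cw-1}.
\end{equation}
The second term is non-negative by the inequality of arithmetic and geometric means. For fixed $w$, the expression $\sqrt h+cw-1$ is concave in $c\in[-1,1]$, and its values at $c=\pm1$ are $e^{\mp w}\pm w-1$. Hence
\[
\sqrt h+cw-1\geq q(|w|),\qquad\mbox{where}\quad q(t)=e^{-t}+t-1 .
\]
The function $q$ is convex, and positive for $t>0$. Putting $t=\av{|w|}$, Jensen's inequality gives
\begin{equation}\label{e:small}
D\geq k\psi+2q(t)\geq0 .
\end{equation}

For large $t$ we need a second estimate. By the inequalities of Jensen and Cauchy--Schwarz, and by (\ref{e:w}),
\[
e^{2t}\leq\av{e^{|w|}}^2\leq\av{e^{2|w|}/s}\av{s}\leq2\av{s}.
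\]
The definition of $D$ then gives
\begin{equation}\label{e:large}
D\geq\av{s}-2t-2\geq{\textstyle\frac12}e^{2t}-2t-2 .
\end{equation}
Using (\ref{e:small}) for $t\leq2$ and (\ref{e:large}) for $t\geq2$, we see that $t^2$ is at most an absolute constant times $D$. Also $\psi^2\leq\psi\leq D/k$. Since $|V|\leq e^{-2r}(t+\frac12\psi)$, the bound on $V$ follows.

Finally, suppose that $D(x)=0$. Then $t=0$, so $w=0$ and $h=1$ almost everywhere on $S_xM$. By (\ref{e:squares}), $\frac12\tr S=s=1$ almost everywhere. So the symmetric map $S(v)$ is the identity for almost every $v$, and by continuity for every $v$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:mob}}:
For $\rho>0$ let $\lambda=\max(0,1-r/\rho)$, and let $I=\int_M\lambda^2e^{-2r}D$, which is finite. Testing Proposition \ref{p:div} against $\lambda^2$ and using Proposition \ref{p:pos}, we get
\[
I\leq2\int_M\lambda|\nabla\lambda||V|\leq2C_1\,I^{1/2}\left(\int_M|\nabla\lambda|^2e^{-2r}\right)^{1/2}.
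\]
By Proposition \ref{p:growth}, the last integral is at most $C_0/\rho$. Thus $I\leq4C_0C_1^2/\rho$, and letting $\rho\to\infty$ shows that $D=0$ almost everywhere. By Proposition \ref{p:pos} and continuity, $U(v)+U(-v)$ is twice the identity for all $v\in SM$.

Differentiate this relation along a geodesic. By (\ref{e:ric}), applied in both directions, we obtain $U(v)^2=U(-v)^2$. Both maps are positive on $v^\perp$, so they are equal, and each is the identity. Then (\ref{e:ric}) says that $R$ is minus the identity. So $M$ has constant curvature $-1$, and there is an isometry $M\to\HH^3$.

The boundary map of this isometry differs from the given one by a homeomorphism of $S^2$ that preserves the chordal cross-ratio. Such a homeomorphism is a M\"obius transformation in the classical sense, and so extends to an isometry of $\HH^3$. \hfill$\Box$

\section{K\"ahler Structures on $\LL(M)$}

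We return to a general manifold $M$.

\begin{Def}\label{d:asym}
A complex structure $\JJ$ on the smooth manifold $\LL(M)$ is \emph{asymptotic} if there are Riemann surface structures $\Sigma_+$ and $\Sigma_-$ on the topological sphere $\partial M$ for which the maps $E_\pm:(\LL(M),\JJ)\to\Sigma_\pm$ are holomorphic. The form $\Omega$ is \emph{K\"ahler} for $\JJ$ if $\Omega(\JJ\cdot,\JJ\cdot)=\Omega$. The K\"ahler metric is then $\GG=\Omega(\JJ\cdot,\cdot)$.
\end{Def}

No relation between $\Sigma_+$ and $\Sigma_-$ is assumed.

\begin{Note}
Let $M$ be a compactly supported perturbation of $\HH^3$ which is still negatively curved. Every ray ends in the unperturbed region, so $E$ is smooth and, by (\ref{e:detA}), $A$ is invertible. By (\ref{e:dE}), $(E_+,E_-)$ is then a diffeomorphism onto its image. Hence $\LL(M)$ carries an asymptotic complex structure biholomorphic to $\PP^1\times\PP^1-\overline\Delta$, although the curvature of $M$ varies.
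\end{Note}

\begin{Prop}\label{p:round}
Suppose that $\Omega$ is K\"ahler for an asymptotic complex structure. Identify $\Sigma_+$ biholomorphically with $S^2$. Then the cross-ratio of $M$ is $\kappa$ times that of $\HH^3$, for some constant $\kappa>0$. The same holds for $\Sigma_-$.
\end{Prop}
\begin{proof}
The map $(E_+,E_-)$ is an injective holomorphic map between complex surfaces, so it is a biholomorphism onto its image. Let $z_\pm$ be local holomorphic coordinates on $\Sigma_\pm$. The real form $\Omega$ has type $(1,1)$, and by Proposition \ref{p:rect} it vanishes on both factors. Hence $\Omega=\re\omega$, where
\[
\omega=F\,dz_+\wedge d\bar z_-
\]
is a globally defined form. The coefficient of $d\bar z_+\wedge dz_+\wedge d\bar z_-$ in $d\Omega=0$ shows that $F$ is holomorphic in $z_+$.

Fix distinct points $\eta_0,\eta_1\in\partial M$, and consider
\[
u(\xi)=\ell(\xi,\eta_1)-\ell(\xi,\eta_0).
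\]
Given $\xi_0\neq\eta_0,\eta_1$, choose a smooth path in $\Sigma_-$ from $\eta_0$ to $\eta_1$, and a disc in $\Sigma_+$ about $\xi_0$, which are disjoint in $\partial M$. Integrating $\omega$ along the path gives a holomorphic 1-form on the disc. By Proposition \ref{p:rect}, $u(\xi)-u(\xi_0)=[\xi_0,\xi;\eta_0,\eta_1]$ is the real part of a primitive of this form. So $u$ is harmonic on $\Sigma_+-\{\eta_0,\eta_1\}$.

Now $u$ tends to $-\infty$ at $\eta_1$ and to $+\infty$ at $\eta_0$. By B\^ocher's theorem, a harmonic function of one sign on a punctured disc is a multiple of $\log|z|$ plus a function harmonic on the disc. The two multiples here are opposite, since the total flux of $u$ vanishes. As harmonic functions on $S^2$ are constant,
\[
\ell(\xi,\eta_1)-\ell(\xi,\eta_0)=\kappa\big(\ell_0(\xi,\eta_1)-\ell_0(\xi,\eta_0)\big)+C,
\]
where $\kappa>0$ and $C$ may depend on $\eta_0$ and $\eta_1$. Letting $\xi\to\eta_j$, we find
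\[
\kappa=\lim_{\xi\to\eta_j}\frac{\ell(\xi,\eta_j)}{\ell_0(\xi,\eta_j)}\qquad\mbox{for }j=0,1 .
\]
So this limit takes the same value at any two points, and $\kappa$ is a constant. Subtracting the identities for two values of $\xi$ gives the claim. For $\Sigma_-$, exchange the roles of the two endpoints.
\end{proof}

This brings us to the characterisation of the K\"ahler structure:

\setcounter{Thm}{0}
\begin{Thm}
The form $\Omega$ is K\"ahler for some asymptotic complex structure $\JJ$ on $\LL(M)$ if and only if $M$ has constant curvature. In that case $\JJ=\pm\JJ_0$.
\end{Thm}
\begin{proof}
Rescaling $g$ multiplies $\Omega$ by a constant, and so does not affect the statement. If $M$ has constant curvature, we may therefore take $M=\HH^3$. By \cite[Theorems 1 and 2]{gg}, $\Omega$ is K\"ahler for $\JJ_0$, and the future endpoint and the antipode of the past endpoint are holomorphic maps to $\PP^1$. Thus $\JJ_0$ is asymptotic.

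Conversely, let $\Omega$ be K\"ahler for an asymptotic $\JJ$. Replacing $g$ by $\kappa^{-2}g$ divides the cross-ratio by $\kappa$, and the curvature is still bounded above by a negative constant. By Proposition \ref{p:round} and Theorem \ref{t:mob}, the rescaled manifold is isometric to $\HH^3$. Moreover, the biholomorphism $\Sigma_+\to S^2$ is the boundary map of an isometry. The same argument applies to $\Sigma_-$, with the same $\kappa$, since $\kappa$ is determined by the curvature.

Hence each of $\Sigma_\pm$ is the round conformal sphere $\partial\HH^3$ with one of its two orientations. So $\JJ$ agrees with $\JJ_0$ up to a sign on each factor. Both factors are Lagrangian, so changing the sign on exactly one of them gives $\Omega(\JJ\cdot,\JJ\cdot)=-\Omega$. We conclude that $\JJ=\pm\JJ_0$.
\end{proof}

\section{Isomorphisms of $\LL(M)$ and Closed Geodesics}

The remaining two results follow by producing a M\"obius map.

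\setcounter{Thm}{2}
\begin{Thm}
Let $\Psi:\LL(M)\to\LL(\HH^3)$ be a symplectic diffeomorphism such that two geodesics have the same future (respectively past) endpoint if and only if their images do. Then $\Psi$ is induced by an isometry $M\to\HH^3$.
\end{Thm}
\begin{proof}
By hypothesis there are bijections $F_\pm:\partial M\to S^2$ with $E_\pm\circ\Psi=F_\pm\circ E_\pm$. They are homeomorphisms, since the maps $E_\pm$ are continuous, open and onto. If $F_+(\xi)=F_-(\eta)$ with $\xi\neq\eta$, then the geodesic from $\eta$ to $\xi$ would be sent to one with equal endpoints. So $F_+=F_-$, and we call this map $F$.

Given four distinct points $\xi_0,\xi_1,\eta_0,\eta_1\in\partial M$, choose disjoint smooth arcs in $S^2$ from $F(\xi_0)$ to $F(\xi_1)$ and from $F(\eta_0)$ to $F(\eta_1)$. Their product is a smooth rectangle $P$ in $\LL(\HH^3)$. Proposition \ref{p:rect}, applied to $P$ and to $\Psi^{-1}\circ P$, shows that $F$ is M\"obius. By Theorem \ref{t:mob} it extends to an isometry. This isometry induces $\Psi$, because a geodesic is determined by its endpoints.
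\end{proof}

\begin{Thm}
Let $N$ be a complete hyperbolic 3-manifold whose limit set is the whole sphere. Let $g$ be a smooth metric on $N$, bi-Lipschitz to the hyperbolic metric, with curvature bounded above by a negative constant. If every closed hyperbolic geodesic is freely homotopic to a closed $g$-geodesic of the same length, then $g$ is isometric to the hyperbolic metric.
\end{Thm}
\begin{proof}
Write $N=\HH^3/\Gamma$, and let $M$ be the universal cover of $(N,g)$. The identity lifts to a bi-Lipschitz map $M\to\HH^3$, which extends to a $\Gamma$-equivariant homeomorphism $F:\partial M\to S^2$. Each loxodromic element $h\in\Gamma$ has an axis in both spaces, with the same translation length $L(h)$. Its attracting and repelling fixed points $h^\pm$ correspond under $F$.

Let $h_1,h_2$ be loxodromic elements with no common fixed point. Then $h_1^nh_2^n$ is loxodromic for large $n$, and in either space we have the formula of Otal \cite{otal} (see also \cite{kim})
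\[
\lim_{n\to\infty}\big(L(h_1^nh_2^n)-L(h_1^n)-L(h_2^n)\big)=[h_1^-,h_2^-;h_2^+,h_1^+].
\]
So $F$ preserves the cross-ratios of these quadruples. The pairs $(h^-,h^+)$ are dense in the square of the limit set, which is $S^2\times S^2$. By continuity $F$ is M\"obius, and by Theorem \ref{t:mob} it extends to an isometry $M\to\HH^3$. An isometry is determined by its boundary map, so this one is $\Gamma$-equivariant and descends to $N$.
\end{proof}

\end{document}
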